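\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\com}{{\mathbb C}}
\newcommand{\ganz}{{\mathbb Z}}
\newcommand{\db}{\bar\partial}
\newcommand{\pf}{\noindent{\bf Proof:}\\}
\newcommand{\pfend}{\begin{flushright}///\end{flushright}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\huge\bf Minimal Surfaces in $S^4$ with\\[2mm] Prescribed Large-Scale Geometry}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\bf Abstract:} We show that every complete oriented surface of bounded geometry, once it is scaled up sufficiently, is conformally bi-Lipschitz equivalent to an immersed minimal surface in the round $S^4$. The bi-Lipschitz constant and the second fundamental form are bounded universally. In particular, every Riemann surface carries a complete conformal minimal immersion into $S^4$ with bounded curvature. For closed surfaces we can moreover make the rescaled distance functions, the normalized area measures and the normalized Laplace spectra converge to those of the given metric. The metric tensors themselves can converge uniformly only on flat tori.
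\end{quote}

\section{Introduction}

It is a classical problem to decide which Riemannian surfaces can be immersed isometrically and minimally into a round sphere. For constant Gau{\ss} curvature $K$ the answer is very restrictive, see Calabi \cite{Cal}, Kenmotsu \cite{Ken} and Bryant \cite{Br85}, and constant negative curvature does not occur even locally. Yau \cite[Problem 101]{Yau} asked whether closed minimal surfaces with $K<0$ exist at all. Following a strategy of Song \cite{Song}, almost hyperbolic examples were recently found by Ancona, Labourie, Roig Sanchis and Toulisse \cite{ALRT}, on surfaces with large symmetry groups and in spheres of large dimension.

If only the conformal class is prescribed, there is no restriction. Bryant \cite{Br82} proved that every closed Riemann surface has a conformal minimal immersion into $S^4$, and Alarc\'on, Forstneri\v{c} and L\'arusson \cite{AFL} obtained complete such immersions of all open Riemann surfaces. These results do not compare the induced metric with a given one.

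In this paper we treat two problems lying in between. We determine the bi-Lipschitz types of complete oriented minimal surfaces of bounded curvature in $S^4$, and the Gromov--Hausdorff limits of closed ones after rescaling. All surfaces are connected, oriented and without boundary. For an immersion $f:\Sigma\to S^4$ we write $g_f$ for the induced metric and $A_f$ for the second fundamental form. Our first main result is a uniform version of Bryant's theorem.
\\ \ \\
{\bf Theorem \ref{bilip}}
{\it There are universal constants $C,t_0$ such that for every complete surface $(\Sigma,g)$ with $|K|\le1$ and injectivity radius at least $1$, and every $t\ge t_0$, there is a conformal minimal immersion $f:\Sigma\to S^4$ with
\[
C^{-1}t^2g\le g_f\le Ct^2g,\qquad |A_f|\le C.
\]}
\hspace*{\fill}$\Box$
\\ \ \\
Conversely, a complete immersion with bounded second fundamental form has bounded curvature and positive injectivity radius, so bounded geometry is the only restriction on the bi-Lipschitz type. The theorem also adds a curvature bound to the result of \cite{AFL}, see Corollary \ref{open}. It fails in $S^3$, where minimal spheres are totally geodesic by \cite{Alm}.

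As in \cite{Br82}, the immersion comes from a pair of meromorphic functions. We place the poles of the first function along a net. Its branch points are not under our control, but they form small clusters, and we prescribe the second function to high order along each cluster so that the branching disappears with a uniform estimate. For holomorphic maps into projective spaces, where no contact condition has to be met, uniform existence theorems are due to Gromov \cite{Gro}, and related estimates at large scale appear in Donaldson \cite{Don}. Solving $\db$ in $L^\infty$ by the maximum principle is a device used for Brody curves by Tsukamoto \cite{Tsu}.

Our second main result removes the constant $C$ at the level of distances. Here $d_g$, $\mu_g$ and $\lambda_j(g)$ denote the distance, the area measure and the Laplace eigenvalues of $g$.
\\ \ \\
{\bf Theorem \ref{limit}}
{\it There are universal constants $C,\gamma>0$ such that every closed surface $(\Sigma,g)$ has, for all large $t$, conformal minimal immersions $f_t:\Sigma\to S^4$ with $|A_{f_t}|\le C$ for which $h_t:=t^{-2}g_{f_t}$ satisfies $C^{-1}g\le h_t\le Cg$ and, as $t\to\infty$,
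\[
d_{h_t}\to d_g\ \mbox{ uniformly},\qquad \mu_{h_t}\to\gamma\mu_g\ \mbox{ weakly},\qquad \lambda_j(h_t)\to\gamma^{-1}\lambda_j(g)\ \mbox{ for all } j.
\]}
\hspace*{\fill}$\Box$
\\ \ \\
Each $h_t$ is critical for one of the functionals $\lambda_j\cdot\mbox{area}$, see \cite{EI}. Hence such critical metrics are dense in every conformal class, both in the measured Gromov--Hausdorff sense for the normalized area measures and in the sense of normalized spectra.

For the proof we make the immersion almost doubly periodic on most of $\Sigma$. The resulting large-scale norm need not be Euclidean. We correct this by lowering the amplitude of the meromorphic functions along a network of geodesics. Such networks are a familiar tool in the approximation of length metrics, compare \cite{Cas} and \cite{BBF}.

Finally, we show that the convergence cannot be improved to uniform convergence of the tensors, and we deduce that every compact length space is a limit of rescaled minimal surfaces in $S^4$. We obtain no control of the sign of the curvature, and we do not address the exact isometric problem.

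\section{Minimal surfaces of bounded geometry}

We use the following facts from \cite{Br82}. The horizontal distribution of the twistor fibration $\com P^3\to S^4$ is the kernel of
\[
\psi_0\,d\psi_2-\psi_2\,d\psi_0+\psi_1\,d\psi_3-\psi_3\,d\psi_1,
\]
and a horizontal holomorphic immersion $[\psi]:\Sigma\to\com P^3$ projects to a conformal minimal immersion $f:\Sigma\to S^4$ with
\begin{equation}\label{speed}
g_f=4\,\frac{|\psi\wedge\psi'|^2}{|\psi|^4}\,|dz|^2 .
\end{equation}
If $x,y$ are meromorphic and $x$ is not constant, then
\begin{equation}\label{bryant}
\psi=\Big(1,\ x,\ y-\frac{xw}{2},\ \frac w2\Big),\qquad w:=\frac{dy}{dx},
\end{equation}
is horizontal, as one checks by substitution.

Throughout, $c$ and $C$ are positive universal constants which may change from line to line, and $\asymp$ means equality up to such factors. We put $D_r=\{|z|<r\}$. A {\it standard chart} at $o\in\Sigma$ is a holomorphic chart $z$ onto $D_{10}$ with $z(o)=0$ and
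\[
g=e^{2\phi}|dz|^2,\qquad |\phi|+|\nabla\phi|\le10^{-2}.
\]
We call $(\Sigma,g)$ {\it admissible} if it is complete, $|K|\le1$, and there is a standard chart at every point. The first lemma shows that this can be achieved by scaling.

\begin{lemma}\label{charts}
There is a universal $t_0$ such that if $(\Sigma,g)$ is complete with $|K|\le1$ and injectivity radius at least $1$, then $(\Sigma,t^2g)$ is admissible for $t\ge t_0$.
\end{lemma}
\pf
We work in the metric $t^2g$, so $|K|\le t^{-2}$. On the ball $B$ of radius $\sqrt t$ around $o$ we solve $\Delta h=K$ with $h=0$ on $\partial B$. For large $t$, the distance $r$ from $o$ satisfies $\Delta r^2\ge2$ on $B$, hence $|h|\le1/(2t)$ by the maximum principle.

The metric $e^{2h}t^2g$ is flat and $B$ is simply connected, so there is a holomorphic developing map $z$ with $z(o)=0$. It is a left inverse of the flat exponential map at $o$, and thus restricts to a chart onto $D_{20}$ for large $t$. In this chart $\phi=-h$, and both $\phi$ and its Euclidean Laplacian are $O(1/t)$. The interior gradient estimate completes the proof.
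\pfend

An {\it amplitude} is a smooth function $a:\Sigma\to(0,1]$ with $|\nabla\log a|\le1$ and $|\Delta\log a|\le1$. Only $a\equiv1$ is needed for Theorem \ref{bilip}. The curvature of a Hermitian holomorphic line bundle is the function $\kappa=-\Delta\log|e|$, where $e$ is a local holomorphic frame.

\begin{lemma}\label{dbar}
Let $(\Sigma,g)$ be admissible, let $a$ be an amplitude, and let $E$ be a Hermitian holomorphic line bundle with $10\le\kappa\le\Lambda$. Let $\alpha$ be a smooth $E$-valued $(0,1)$-form with $|\alpha|\le Ma^j$, where $j\in\{1,2\}$. Then $\db\db^*v=\alpha$ has exactly one bounded solution, and $T\alpha:=\db^*v$ satisfies
\[
\db\,T\alpha=\alpha,\qquad |v|+|T\alpha|\le C(\Lambda)Ma^j .
\]
\end{lemma}
\pf
On $E$-valued $(0,1)$-forms we have $2\db\db^*=\nabla^*\nabla+\kappa+K$, and $\kappa+K\ge9$. Hence the equation has a solution with zero boundary values on each domain of a smooth compact exhaustion of $\Sigma$. By Kato's inequality,
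\[
(-\Delta+9)|v|\le2Ma^j .
\]
Since $\Delta a^j\le6a^j$, the maximum principle gives $|v|\le Ma^j$.

In a standard chart, solving a Poisson equation yields a holomorphic frame over $D_5$ for which $\log|e|$ is bounded in $C^1$ by $C(\Lambda)$. In this frame the equation is uniformly elliptic, with Lipschitz leading coefficient and bounded lower order coefficients. Interior estimates therefore bound $v$ in $W^{2,4}(D_1)$, hence in $C^{1,1/2}(D_1)$, by $C(\Lambda)Ma(o)^j$. Passing to the limit along the exhaustion, we obtain the solution and the estimate.

If $v$ is a bounded solution for $\alpha=0$, then $\Delta|v|\ge9|v|$. Comparison with $\frac45(1+|z|^2/4)\sup|v|$ on $D_1$ shows $|v|(o)\le\frac45\sup|v|$ for every $o$. Hence $v=0$.
\pfend

A {\it net} is a maximal subset $P\subset\Sigma$ whose points have mutual distance at least $9/10$. For example, $\ganz+i\ganz$ is a net in $\com$. We now come to the main construction.

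\begin{proposition}\label{main}
Let $(\Sigma,g)$ be admissible, with a chosen standard chart $z_o$ at each point $o$, a net $P$ and an amplitude $a$. Then there is a conformal minimal immersion $f:\Sigma\to S^4$ with
\begin{equation}\label{twosided}
g_f=\sigma^2g,\qquad c_*a^4\le\sigma\le Ca^{-4},
\end{equation}
where $c_*>0$ and $C$ are universal.
\end{proposition}
\pf
We fix a cut-off function $\chi\in C_0^\infty(D_{1/4})$ with $\chi=1$ on $D_{1/8}$. We also fix a radial $b\in C_0^\infty(D_3)$ with $b\ge0$, $b>0$ on $\overline D_2$ and $\int b=2\pi$, and let $G$ be the radial solution of $\Delta G=2\pi\delta_0-b$ which vanishes outside $D_3$. The sum $\varphi_P:=\sum_{p\in P}G(z_p)$ has a bounded number of nonzero terms at each point, and
\[
e^{\varphi_P}\asymp\min\{1,{\rm dist}(\cdot,P)\},\qquad -\Delta\varphi_P\asymp1\quad\mbox{on }\Sigma-P .
\]

{\it Step 1: The first function.} We regard sections of ${\cal O}(mP)$ as functions $u$, with the norm $|u|e^{m\varphi_P}$. This is a smooth metric of curvature $-m\Delta\varphi_P$, so Lemma \ref{dbar} applies for a universal $m\ge1$. We put $n:=m+1$ and
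\[
x^0:=\sum_{p\in P}a(p)\chi(z_p)z_p^{-n},\qquad x:=x^0-T\db x^0 ,
\]
where $\db x^0$ is extended by zero over $P$. Then $x$ is meromorphic, its poles are the points of $P$, and $|x-x^0|\le Ca\,e^{-m\varphi_P}$. In particular
\begin{equation}\label{xpole}
x=a(p)z_p^{-n}\big(1+O(|z_p|)\big)\quad\mbox{for }|z_p|<1/8 .
\end{equation}
Let $Z$ be the zero divisor of $dx$, and put
\[
W:=a^{-1}|dx|_g\,e^{(n+1)\varphi_P}.
\]
This function is smooth and positive outside $Z$, also at $P$. By Cauchy's estimates and (\ref{xpole}), there are universal $c_0>0$ and $0<r_0<1/64$ with
\[
W\le C\ \mbox{ on }\Sigma,\qquad W\ge c_0\ \mbox{ on each disc }\{|z_p|\le4r_0\},\ p\in P.
\]
Outside these discs $W$ is locally Lipschitz with a universal constant.

{\it Step 2: The clusters.} We claim that there is a universal $0<\theta<c_0/2$ such that every component of $\{W<2\theta\}$ has diameter at most $r_0$. For $o\in\Sigma$ and $z=z_o$ consider
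\[
F(z):=a(o)^{-1}x'(z)\prod_{p\in P,\ |z(p)|<5}\big(z-z(p)\big)^{n+1}.
\]
This function is holomorphic, and $|F|\asymp W$ on $D_4$. So $|F|\le C$ on $D_4$, and $|F|\ge c$ at a point of $P$ in $D_1$. If the claim were false, we would obtain a sequence of such functions tending to zero along paths from $0$ to $\{|z|=r_0/2\}$. A subsequential limit would be a nonzero holomorphic function with a zero on every circle $\{|z|=s\}$, $0<s\le r_0/2$, which is impossible.

In each component $U$ of $\{W<2\theta\}$ we choose a point $o_U$ at which $W$ is minimal, and we write $z_U:=z_{o_U}$. The disc $\{|z_U|<2r_0\}$ contains $U$ and has distance at least $r_0$ from $P$. On it we define
\[
y_U:=a(o_U)\int_{o_U}z_U\,dx,\qquad\mbox{so that }|y_U|\le Ca^2 .
\]

{\it Step 3: The second function.} Let $Q$ consist of the points $z_p=r_0$, $p\in P$, and put $\varphi_Q:=\sum_pG(z_p-r_0)$. The sets $P$, $Q$ and $Z$ are disjoint. On ${\cal O}(m'Q-4Z)$ we use the smooth metric $|u|e^{m'\varphi_Q}W^{-4}$. Outside $P\cup Q\cup Z$ its curvature equals
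\[
-m'\Delta\varphi_Q+4\big(K-\Delta\log a+(n+1)\Delta\varphi_P\big).
\]
As $-\Delta\varphi_Q\asymp1$, Lemma \ref{dbar} applies for a universal $m'\ge1$. We put $n':=m'+1$, fix a smooth $\beta$ with $\beta=1$ on $[0,1]$ and $\beta=0$ on $[3/2,\infty)$, and define
\[
y^0:=\sum_U{\bf 1}_U\,\beta\Big(\frac W\theta\Big)y_U
+\sum_{p\in P}a(p)^2\Big[\chi\Big(\frac{z_p}{r_0}\Big)z_p^{1-n}+\chi\Big(\frac{z_p-r_0}{r_0}\Big)(z_p-r_0)^{-n'}\Big].
\]
The supports of the terms are disjoint and locally finite. The form $\db y^0$ vanishes on $\{W<\theta\}$ and near $P\cup Q$, where we extend it by zero, and its norm in the bundle metric is at most $Ca^2$. Hence $y:=y^0-T\db y^0$ is meromorphic with
\begin{equation}\label{yest}
|y-y^0|\le Ca^2W^4e^{-m'\varphi_Q}.
\end{equation}

{\it Step 4: The induced metric.} Let $\psi$ be given by (\ref{bryant}), and fix $o\in\Sigma$. Replacing $(x,y)$ by $(x/a(o),y/a(o)^2)$ changes $\psi$ by a diagonal matrix of condition number $a(o)^{-2}$. This changes $|\psi\wedge\psi'|/|\psi|^2$ by a factor between $a(o)^4$ and $a(o)^{-4}$. After the replacement, all estimates above hold near $o$ with $a/a(o)\asymp1$ in place of $a$. By (\ref{speed}) it thus suffices to show, assuming $a\asymp1$ near $o$, that
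\begin{equation}\label{goal}
|\psi\wedge\psi'|/|\psi|^2\asymp1\quad\mbox{at }o.
\end{equation}

Near $p\in P$ we put $z=z_p$. By (\ref{xpole}) and (\ref{yest}),
\[
x=z^{-n}X,\qquad y=z^{1-n}Y,\qquad w=zV,
\]
with universally bounded holomorphic $X,Y,V$ on $\{|z|<r_0/8\}$. Here $|X(0)|\asymp|Y(0)|\asymp1$ and $nX(0)V(0)=(n-1)Y(0)$. The lift
\[
\tilde\psi:=z^n\psi=\big(z^n,\ X,\ z(Y-XV/2),\ z^{n+1}V/2\big)
\]
is holomorphic and bounded, with $\tilde\psi(0)=(0,X(0),0,0)$ and $\tilde\psi_2'(0)=\frac{n+1}{2n}Y(0)$.

Near a point of $Q$ we put $z=z_p-r_0$. On $\{|z|<r_0/8\}$ the function $x$ is bounded, $|x'|\asymp1$, and $y=z^{-n'}Y$ with $Y$ bounded and $|Y(0)|\asymp1$. So $\tilde\psi:=z^{n'+1}\psi$ is holomorphic and bounded. Using $\psi_2\psi_3'-\psi_3\psi_2'=yw'/2-w^2x'/4$, we calculate
\[
\tilde\psi_3(0)=-\frac{n'Y(0)}{2x'(0)},\qquad
(\tilde\psi_2\tilde\psi_3'-\tilde\psi_3\tilde\psi_2')(0)=\frac{n'(n'+2)Y(0)^2}{4x'(0)}.
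\]
In both cases $|\tilde\psi|\asymp|\tilde\psi\wedge\tilde\psi'|\asymp1$ at $z=0$. By Cauchy's estimates, (\ref{goal}) follows whenever $o$ lies within a universal distance $r_1$ of $P\cup Q$.

For all other $o$, the functions $x,y$ and their derivatives are bounded near $o$. Since $\psi_0=1$, both $x'$ and $w'/2$ are components of $\psi\wedge\psi'$. It is therefore enough to prove
\[
|w|+|w'|\le C,\qquad |x'|+|w'|\ge c\qquad\mbox{at }o.
\]
If $W(o)\ge\theta/2$, then $|x'|\ge c$, and this is clear. Otherwise a disc of universal radius around $o$ lies in $\{W<\theta\}$, and hence in one component $U$. We use $z=z_U$ there. By (\ref{yest}) we have $y=y_U+(x')^4s$ on this disc, with $s$ holomorphic and bounded. Thus
\[
w=a(o_U)z+4(x')^2x''s+(x')^3s',\qquad w'=a(o_U)+O(|x'|)\quad\mbox{at }o,
\]
which gives both inequalities.
\pfend

The first main theorem is the case of constant amplitude.

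\begin{theorem}\label{bilip}
There are universal constants $C,t_0$ such that for every complete surface $(\Sigma,g)$ with $|K|\le1$ and injectivity radius at least $1$, and every $t\ge t_0$, there is a conformal minimal immersion $f:\Sigma\to S^4$ with
\[
C^{-1}t^2g\le g_f\le Ct^2g,\qquad |A_f|\le C.
\]
\end{theorem}
\pf
By Lemma \ref{charts} we can apply Proposition \ref{main} to $(\Sigma,t^2g)$ with $a\equiv1$ and any net. In a standard chart, $f$ solves $\Delta f=-|\nabla f|^2f$ with $|\nabla f|\asymp1$. Interior estimates bound its second derivatives at the centre, and hence $|A_f|\le C$.
\pfend

M\"uller and Nardmann \cite{MN} proved that every conformal class on a manifold contains a complete metric with bounded curvature and positive injectivity radius. Applying the theorem to a multiple of such a metric, we obtain the following.

\begin{corollary}\label{open}
Every Riemann surface has a complete conformal minimal immersion into $S^4$ whose second fundamental form is bounded by a universal constant.
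\end{corollary}

\section{Limit metrics for fixed conformal class}

We first examine the construction of Proposition \ref{main} for $\Sigma=\com$, $P=\ganz+i\ganz$, $z_o=z-o$ and a constant amplitude $a\in(0,1]$. We call this the {\it model}.

By the uniqueness in Lemma \ref{dbar}, we have $x=ax_1$ with $x_1$ doubly periodic, and $W$ is doubly periodic and independent of $a$ and $\theta$. We decrease the universal constant $\theta$ once and for all, so that in the model $\{W\le2\theta\}$ is a disjoint union of closed topological discs, each containing exactly one zero of $dx$, whose interiors form $\{W<2\theta\}$. The constant $c_*$ refers to this $\theta$. The points $o_U$ are then the zeros of $dx$, and uniqueness gives $y=a^2y_1$ with $y_1$ doubly periodic. The model curve is
\begin{equation}\label{model}
\Big(1,\ ax_1,\ a^2\Big(y_1-\frac{x_1w_1}2\Big),\ \frac{aw_1}2\Big),\qquad w_1=\frac{dy_1}{dx_1}.
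\end{equation}
It induces a metric $\varrho_a^2|dz|^2$, where $\varrho_a(z)$ is positive, doubly periodic in $z$ and continuous in $(a,z)$.

A periodic metric has a stable norm, see \cite[\S8.5]{BBI}. This is a norm $N_a$ on $\com\cong{\mathbb R}^2$ such that the distance $d_a$ of $\varrho_a^2|dz|^2$ satisfies
\begin{equation}\label{stable}
d_a(z,z')/N_a(z-z')\to1\quad\mbox{as }|z-z'|\to\infty .
\end{equation}
Since $\varrho_{a'}/\varrho_a\to1$ uniformly as $a'\to a$, this convergence is locally uniform in $a$, and $\nu(a):=\min_{|v|=1}N_a(v)$ is continuous.

By (\ref{twosided}) we have $\nu(1)\ge c_*$. On the other hand, the vector (\ref{model}) has no poles on the line ${\rm Im}\,z=1/2$. So $\varrho_a\to0$ uniformly on this line, and $\nu(a)\to0$, as $a\to0$. Let $a_*$ be the largest $a\in(0,1]$ with $\nu(a)=c_*$. Then there is a unit vector $v_*$ with
\begin{equation}\label{astar}
N_{a_*}(v_*)=c_*,\qquad N_a(v)\ge c_*|v|\quad\mbox{for all }v\in\com,\ a\in[a_*,1].
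\end{equation}

The next lemma shows that the construction reproduces the model wherever its data are locally those of the model.

\begin{lemma}\label{local}
Let $(\Sigma,g)$ be closed, let $a:\Sigma\to[a_*,1]$ be smooth, and let $\zeta$ be a holomorphic chart on an open set $B$ with $g=|d\zeta|^2$. For large $t$, apply Proposition \ref{main} to $(\Sigma,t^2g)$, with a net satisfying $P\cap B=\{t\zeta\in\ganz+i\ganz\}$ and with the charts $z_o=t(\zeta-\zeta(o))$ on every given compact subset of $B$. Then the factors $\sigma_t$ in (\ref{twosided}) satisfy
\[
\sigma_t(o)\big/\varrho_{a(o)}\big(t\zeta(o)\big)\to1\quad\mbox{as }t\to\infty,
\]
locally uniformly in $o\in B$.
\end{lemma}
\pf
For large $t$, the metric $t^2g$ is admissible and $a$ is an amplitude for it. Take $t_k\to\infty$ and $o_k\to o\in B$, and use the coordinate $z=t_k\zeta-\ell_k$, where $\ell_k$ is a lattice point nearest to $t_k\zeta(o_k)$. On any fixed disc in $\com$, the metric, the net and the charts eventually agree with those of the model, and $a$ tends smoothly to the constant $a(o)$.

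The solutions $v$ of Lemma \ref{dbar} used in Step 1 are uniformly bounded. By interior estimates they subconverge in $C^1_{loc}$ to a bounded solution of the model equation, and that solution is unique. Hence the functions $x_k$ converge to $a(o)x_1$, and $W_k\to W$ locally uniformly.

Consider one of the discs forming $\{W\le2\theta\}$. For large $k$, the support of $\beta(W_k/\theta)$ near this disc lies in a single component $U_k$ of $\{W_k<2\theta\}$, and $U_k$ lies in any prescribed neighbourhood of the disc. By Hurwitz's theorem $U_k$ contains a zero of $dx_k$. So $o_{U_k}$ is such a zero, and it converges to the zero of $dx_1$ in the disc. It follows that the functions $y_k^0$ and the forms $\db y_k^0$ converge to those of the model.

Fix a meromorphic function $H$ on $\com$ with divisor $4(n+1)P-m'Q$. On any fixed disc and for large $k$, the function $(x_k')^4H$ is a holomorphic frame of the bundle in Step 3. In these frames the bundle metrics and the forms $\db y_k^0$ converge smoothly. The uniqueness argument applies again and shows that $y_k\to a(o)^2y_1$.

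Therefore the local holomorphic lifts of $[\psi]$ from Step 4, which are bounded above and below, converge to those of the model. The assertion follows from (\ref{speed}).
\pfend

We can now prove the second main theorem.

\begin{theorem}\label{limit}
There are universal constants $C,\gamma>0$ such that every closed surface $(\Sigma,g)$ has, for all large $t$, conformal minimal immersions $f_t:\Sigma\to S^4$ with $|A_{f_t}|\le C$ for which $h_t:=t^{-2}g_{f_t}$ satisfies $C^{-1}g\le h_t\le Cg$ and, as $t\to\infty$,
\[
d_{h_t}\to d_g\ \mbox{ uniformly},\qquad \mu_{h_t}\to\gamma\mu_g\ \mbox{ weakly},\qquad \lambda_j(h_t)\to\gamma^{-1}\lambda_j(g)\ \mbox{ for all } j.
\]
\end{theorem}
\pf
Let $\varepsilon>0$ be small. We choose a finite $\varepsilon$-dense subset of $\Sigma$ and join any two of its points by a minimizing geodesic. Two minimizing geodesics meet in at most two points or in a segment, so the union $\Gamma$ is a finite graph with smooth edges.

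We choose finitely many disjoint closed discs $B_i$, with holomorphic charts $\zeta_i$ defined near them, such that:
\begin{itemize}
\item the length elements $|d\zeta_i|$ and $|\cdot|_g$ differ on $B_i$ by a factor less than $1+\varepsilon$;
\item $\Gamma\cap B_i$ is empty or an arc whose unit tangent in the chart $\zeta_i$ is within $\varepsilon$ of $\pm v_*$;
\item $\Gamma-\bigcup B_i$ has length less than $\varepsilon$, and $\Sigma-\bigcup B_i$ has area less than $\varepsilon$.
\end{itemize}
To achieve this we first line up small discs along the edges and rotate their charts. Then we fill the complement of these discs and of $\Gamma$ by Vitali's covering theorem. Let $\tilde g$ be a conformal metric which equals $|d\zeta_i|^2$ near each $B_i$ and whose lengths differ from those of $g$ by a factor at most $1+\varepsilon$.

Next we choose a smooth $a:\Sigma\to[a_*,1]$ such that the support $S$ of $1-a$ lies in the interior of $\bigcup B_i$ and has area less than $\varepsilon$. We require $a=a_*$ near finitely many closed arcs of $\Gamma$ in this interior which cover all of $\Gamma$ except for length $2\varepsilon$.

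For large $t$ we extend the set $\bigcup_i\{o\in B_i:\ t\zeta_i(o)\in\ganz+i\ganz\}$ to a net of $(\Sigma,t^2\tilde g)$. This adds no points to a given compact subset of the interior of $B_i$ once $t$ is large. At $o\in B_i$ we use the chart $t(\zeta_i-\zeta_i(o))$. Let $f_t$ be the immersion of Proposition \ref{main}, and put for the moment
\[
h_t:=(c_*t)^{-2}g_{f_t}.
\]
As $a\ge a_*$ and $a_*$ is universal, we get $C^{-1}g\le h_t\le Cg$, and $|A_{f_t}|\le C$ as in Theorem \ref{bilip}. Lemma \ref{local} applies on every relatively compact open subset of the interior of $B_i$.

{\it Lower bound for the distance.} Choose $0<\delta\le\varepsilon$ so small that the closed $\tilde g$-balls of radius $\delta$ meeting $S$ lie in a fixed compact subset of the interior of $\bigcup B_i$, and that $\varrho_{a(o)}\le(1+\varepsilon)\varrho_{a(o')}$ whenever $d_{\tilde g}(o,o')\le\delta$. Consider a path in a ball of radius $\delta$ from its centre $o$ to its boundary.

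If the ball misses $S$, the $h_t$-length of the path is at least $\delta$ by (\ref{twosided}). Otherwise Lemma \ref{local} gives $\sigma_t\ge(1+\varepsilon)^{-2}\varrho_{a(o)}(t\zeta_i)$ on the ball for large $t$. By (\ref{stable}) and (\ref{astar}), the $h_t$-length is then at least $(1+\varepsilon)^{-3}\delta$ for large $t$, uniformly in $o$. Cutting an arbitrary path into successive pieces of this kind, we conclude
\[
d_{h_t}\ge(1+\varepsilon)^{-3}(d_{\tilde g}-\delta).
\]

{\it Upper bound for the distance.} Take a subarc of one of the arcs near which $a=a_*$, and divide it into short pieces. As $\varrho_{a_*}\asymp1$, a shortest path for the length element $\varrho_{a_*}(t\zeta_i)|d\zeta_i|$ between the ends of a piece of length $l$ stays within distance $Cl$ of it. If the pieces are short enough, independently of $t$, these paths lie in a fixed compact subset of the interior of $B_i$ on which $a=a_*$.

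The chords of the pieces have directions within $C\varepsilon$ of $\pm v_*$. By Lemma \ref{local}, (\ref{stable}) and (\ref{astar}), the $h_t$-distance between the ends of the subarc is thus at most $1+C\varepsilon$ times its length for large $t$. The rest of $\Gamma$ has $h_t$-length at most $C\varepsilon$, and every point of $\Sigma$ has $h_t$-distance at most $C\varepsilon$ from the chosen finite set. Applying this to the finitely many geodesics, we get
\[
d_{h_t}\le(1+C\varepsilon)d_g+C\varepsilon\quad\mbox{for large }t.
\]

{\it Area and eigenvalues.} We put $\gamma:=c_*^{-2}\int_{[0,1]^2}\varrho_1^2$. By Lemma \ref{local} and periodicity, $\mu_{h_t}\to\gamma\mu_{\tilde g}$ weakly on the interior of $\bigcup B_i-S$. The complement of this set has area less than $2\varepsilon$, and the densities are universally bounded. Hence
\[
\limsup_{t\to\infty}\Big|\int u\,d\mu_{h_t}-\gamma\int u\,d\mu_g\Big|\le C\varepsilon\,(1+\mu_g(\Sigma))\sup|u|
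\]
for every continuous $u$. We now let $\varepsilon=\varepsilon(t)$ tend to zero sufficiently slowly and rename $c_*t$ as $t$. This proves the convergence of the distances and of the measures.

Finally, $h_t$ and $g$ are conformal and so have the same Dirichlet integral. The densities $d\mu_{h_t}/d\mu_g$ converge weakly$^*$ to $\gamma$ in $L^\infty$. By Rellich's theorem, $\int u^2d\mu_{h_t}\to\gamma\int u^2d\mu_g$ uniformly on bounded subsets of $W^{1,2}(\Sigma)$, and the min-max principle yields $\lambda_j(h_t)\to\gamma^{-1}\lambda_j(g)$.
\pfend

\noindent{\large\bf Remark:}\\
The oscillation of the tensors $h_t$ cannot be avoided. Let $f_k:(\Sigma,g)\to S^4$ be conformal minimal immersions of a closed surface with $t_k^{-2}g_{f_k}\to g$ uniformly and $t_k\to\infty$. We claim that $(\Sigma,g)$ is a flat torus.

In holomorphic charts rescaled by $t_k$ around any sequence of points, the $f_k$ are harmonic maps with bounded gradient. So they subconverge smoothly to an isometric minimal immersion $f:\com\to S^4$. By \cite{Ken} and \cite{Br85}, every such $f$ covers a Clifford torus in a great $S^3$, and hence $|\langle f_{zz},f_{zz}\rangle|=1/4$ for the complex bilinear product. The holomorphic quartic differentials $q_k=\langle f_{k,zz},f_{k,zz}\rangle dz^4$ therefore satisfy
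\[
2t_k^{-2}|q_k|^{1/2}\to g\quad\mbox{uniformly}.
\]
For large $k$ they have no zeros, so $\Sigma$ is a torus and $|q_k|^{1/2}$ is a flat conformal metric. All such metrics are proportional, hence $g$ is flat.
\hspace*{\fill}$\Box$
\\ \ \\
If we give up the universal bi-Lipschitz bound, the conformal class and the limit can be prescribed independently.

\begin{corollary}
Let $\Sigma$ be a closed Riemann surface and $g$ any Riemannian metric on $\Sigma$, not necessarily conformal. Then there are conformal minimal immersions $f_k:\Sigma\to S^4$ with $|A_{f_k}|\le C$ and numbers $t_k\to\infty$ such that $t_k^{-1}d_{g_{f_k}}\to d_g$ uniformly. Moreover, a compact metric space is a Gromov--Hausdorff limit of rescaled closed minimal surfaces in $S^4$ if and only if it is a length space.
\end{corollary}
\pf
Fix a conformal metric $g_0\ge g$, and let $\Gamma$ be the graph of the previous proof for $g$ and $\varepsilon$. We put $\eta=1$ outside $\Gamma$ and $\eta=|\tau|_g/|\tau|_{g_0}$ on the open edges, where $\tau$ is the tangent. At a vertex we take the least of the limits along the edges. Then $\eta$ is lower semicontinuous and lies between positive constants.

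The velocity of a Lipschitz path is zero or tangent to an edge at almost every time at which the path lies in $\Gamma$. So its $\eta^2g_0$-length is at least its $g$-length, with equality for paths in $\Gamma$. Hence
\[
d_g\le d_{\eta^2g_0}\le d_g+C(g,g_0)\,\varepsilon .
\]
Let $\eta_j$ be smooth positive functions increasing to $\eta$. Applying the Arzel\`a--Ascoli theorem to shortest paths, and using lower semicontinuity of length and monotone convergence, we see that $d_{\eta_j^2g_0}\to d_{\eta^2g_0}$ pointwise. The convergence is uniform by equicontinuity. Thus $d_g$ is a uniform limit of distances of smooth conformal metrics, and the first assertion follows from Theorem \ref{limit}.

Gromov--Hausdorff limits of compact length spaces are length spaces, see \cite[\S7.5]{BBI}. Conversely, by Cassorla \cite{Cas}, every compact length space is a Gromov--Hausdorff limit of closed oriented Riemannian surfaces, and Theorem \ref{limit} applies to each of these.
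\pfend

\end{document}
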